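\documentclass[11pt]{amsart}
\usepackage{mathtools,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ul}{\underline{u}}
\newcommand{\uh}{\overline{u}}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}

\title[The Dean--Kawasaki equation with correlated It\^o noise]{Existence and nonuniqueness for the Dean--Kawasaki equation with correlated It\^o noise}
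\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Dean--Kawasaki equation with correlated noise is well-posed when the noise is of Stratonovich type. With the It\^o noise of Dean's derivation it is backward parabolic at low density, and solutions were known only locally in time. We prove on the torus, in every dimension and for every strength of the noise, that the It\^o equation has global, nonnegative, probabilistically strong solutions for all uniformly positive initial data in $L^2$. Solutions are pathwise unique exactly until the density falls below one particle per correlation cell. This has positive probability before any given time, and there are uncountably many solutions with distinct laws. Every solution has infinite time-integrated Fisher information with positive probability. The construction is a Baire category argument, with oscillations that are carried by the stochastic flow of the noise.
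\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Dean--Kawasaki equation with correlated It\^o noise
\begin{equation}\label{dk}
\partial_t\rho=\Delta\rho-\nabla\cdot(\sqrt{\rho}\dd\xi)\;\;\textrm{in}\;\;\T^d\times(0,T),\qquad \rho(\cdot,0)=\rho_0,
\end{equation}
where the $\R^d$-valued noise $\xi$ is white in time, regular in space, and has spatially constant quadratic variation $\langle\xi\rangle_1$. It is the equation of Dean \cite{D96} and Kawasaki \cite{K94} with the white noise cut off at a positive length scale and nothing else changed.

Fehrman \cite[Section~1.1]{F25} explains the obstruction to solving \eqref{dk}: however small the noise, the equation is backward parabolic where $\rho<\langle\xi\rangle_1/8$. The existing global theories therefore alter the equation, either by adding the Stratonovich correction \cite{F25,FG24} or by smoothing the square root \cite{DKP}. For \eqref{dk} itself, Gess, Wu, and Zhang \cite{GWZ} construct a solution up to a stopping time, before which the density stays away from the backward region. We show that global solutions exist, and we determine when they are unique. The answer involves the critical density $\rho_*=\langle\xi\rangle_1/2$ and the well-posed \emph{relaxed equation}
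\begin{equation}\label{relaxed}
\partial_t\bar\rho=\Delta\bar\rho-\nabla\cdot\Big(\min\Big\{\frac{\bar\rho}{\sqrt{\rho_*}},\sqrt{\bar\rho}\Big\}\dd\xi\Big),\qquad\bar\rho(\cdot,0)=\rho_0.
\end{equation}

\begin{thm}[cf.\ Theorems~\ref{thm_unique}, \ref{thm_exist}, \ref{thm_nonunique}, and \ref{thm_fisher}]\label{thm_main}
Under Assumption~\ref{assume}, let $\rho_0\in L^2(\T^d)$ satisfy $\essinf\rho_0>0$.
\begin{enumerate}[(i)]
\item \emph{Existence and nonuniqueness}: equation \eqref{dk} has nonnegative, mass preserving weak solutions on $[0,T]$, in the sense of Definition~\ref{def_sol}, that are adapted to the filtration of the noise. For every $\ve>0$ there are such solutions, with uncountably many distinct laws, that almost everywhere avoid the interval $(\ve,\rho_*-\ve)$.
\item \emph{Relaxation}: as $\ve\to0$, the solutions that avoid $(\ve,\rho_*-\ve)$ converge to $\bar\rho$ in $H^{-1}(\T^d)$, in mean square and uniformly in time.
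\item \emph{The threshold for uniqueness}: let $\tau_*$ be the first time that $\bar\rho$ falls below $\rho_*$, as defined in \eqref{taustar}. For a stopping time $\tau\leq T$, all weak solutions agree on $[0,\tau]$ if and only if $\tau\leq\tau_*$ a.s. We have $\P(\tau_*<t)>0$ for every $t\in(0,T]$, and $\tau_*>0$ a.s.\ if $\essinf\rho_0>\rho_*$.
\item \emph{Irregularity}: for every weak solution and every $t\in(0,T]$,
\[\P\Big(\int_0^t\int_{\T^d}|\nabla\sqrt\rho|^2=\infty\Big)>0.\]
\end{enumerate}
Part (iv) holds for every nonnegative, nonzero $\rho_0\in L^2(\T^d)$.
\end{thm}

The threshold has a physical meaning. For $N$ particles of mass $1/N$, the noise is $\sqrt{2/N}$ times white noise. If we keep $M$ of its Fourier modes, then $\rho_*=M/N$, which is the density of one particle per cell of volume $1/M$. Part (i) therefore produces solutions in which a region is either almost empty or carries essentially at least one particle per cell. This may be compared with the theorem of Konarovskyi, Lehmann, and von Renesse \cite{KLR} that, for white noise, every solution is the empirical measure of $N$ particles. Part (iv) shows that the roughness of our solutions cannot be avoided: no solution obeys the entropy estimate of the Stratonovich theory.

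\subsection{Interfaces and the critical density}\label{sec_interfaces}
By scaling, let $\langle\xi\rangle_1=2$, so that $\rho_*=1$. The linear It\^o equation $\partial_t\ell=\Delta\ell-\nabla\cdot(\ell\dd\xi)$ is then the continuity equation for the stochastic flow of $\xi$. It does not smooth, and it transports arbitrarily fine patterns. Equation \eqref{dk} differs from it by the term $-\nabla\cdot(g\dd\xi)$, where $g=\sqrt\rho-\rho$.

Each value $g\in[0,1/4)$ is attained at two densities $\rho_-<\rho_+$, which satisfy $\sqrt{\rho_-}+\sqrt{\rho_+}=1$. A density can therefore jump between $\rho_-$ and $\rho_+$ while $g$ remains continuous. For example, if $\xi=\sqrt2B_t$ is constant in space, then $\rho_-+(\rho_+-\rho_-)\one_{A}(x-\xi_t)$ solves \eqref{dk} for every measurable set $A$. Fine mixtures of the two phases have an averaged noise coefficient on the chord of slope one from $(\rho_-,\sqrt{\rho_-})$ to $(\rho_+,\sqrt{\rho_+})$. The longest such chord joins $\rho=0$ to $\rho=1$. This explains \eqref{relaxed}, and it explains why uniqueness is lost at four times the density at which parabolicity is lost.

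\subsection{Oscillations by damping}\label{sec_method}
Noise that depends on space compresses and dilates the phases, so mass has to pass continually from one phase to the other. Convex integration would usually achieve this with perturbations of compact support in time. These are not available here. The difference $w$ of two solutions satisfies $\E[w_t|\F_s]=e^{(t-s)\Delta}w_s$, so $w_t=0$ a.s.\ forces $w_s=0$ a.s.\ for all $s<t$. Every perturbation thus persists, and it may later reach the region of high density, where there is no freedom in the equation, or destroy positivity.

We instead treat $g$ as a control and solve a monotone equation again after each perturbation. The sum $u=\rho+g$ is damped at a large rate toward a rapidly oscillating two-phase pattern that moves with the flow. The same damping term is placed in a heat equation for $g$, so it cancels from the equation for $\rho=u-g$. If the pattern has the correct local averages, this term converges weakly to zero as the frequency grows, and $g$ changes by a uniformly small amount. A single explicit lower barrier then shows both that $\rho$ stays positive and that it lies close to the two phases. The argument requires no spatial regularity of $\rho$.

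\subsection{Comparison to \cite{F25}, \cite{GWZ}, and \cite{DKP}}
In \cite[Section~1.1]{F25}, equation \eqref{dk} is the case $\theta=0$ of the family obtained by adding $\frac{\theta\langle\xi\rangle_1}{4}\Delta\log(\rho)$ to its righthand side. The theory of that paper applies for $\theta\geq1/2$, and it is observed there that $L^1$-contraction fails for smaller $\theta$. In \cite{GWZ} the well-posedness of conservative It\^o equations with irregular coefficients is described as an open problem, and local solutions are obtained by Moser iteration. The positivity of $\tau_*$ in Theorem~\ref{thm_main} is a variant of that result, and we include a short proof. Djurdjevac, Kremp, and Perkowski \cite{DKP} replace the square root by a function that is linear near zero, and they solve the resulting equation by monotonicity in $H^{-1}$. We use their functional setting throughout. Part (ii) shows that a coefficient of their type, taken with the critical slope, is the relaxation of the square root.

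We work on the torus with a homogeneous diffusion. We do not treat the boundary conditions of \cite{F25}, the range $\theta\in(0,1/2)$, or existence for initial data with vacuum.

\subsection{Comments on the literature}
The well-posedness of the Stratonovich equation is due to Fehrman and Gess \cite{FG24}, with extensions to bounded domains by Popat \cite{Pop} and Fehrman \cite{F25}. For It\^o noise, discretized and spectrally regularized equations were analyzed by Cornalba and Fischer \cite{CF} and by Damnjanovi\'c, Djurdjevac, and Perkowski \cite{DDP}. These equations do not preserve positivity. We know of no earlier global existence or nonuniqueness result for \eqref{dk}.

H\"ollig \cite{Hol} first constructed infinitely many two-phase solutions of a deterministic forward-backward heat equation. Zhang \cite{Zha} and Kim and Yan \cite{KY} developed this by means of differential inclusions. Our use of subsolutions and of Baire's theorem follows these works and De Lellis and Sz\'ekelyhidi \cite{DLS}. Convex integration for stochastic fluid equations was developed by Breit, Feireisl, and Hofmanov\'a \cite{BFH} and by Hofmanov\'a, Zhu, and Zhu \cite{HZZ}. In those equations the oscillations interact through the drift, whereas the only nonlinearity of \eqref{dk} lies in the stochastic integral. Damping toward a target is familiar from data assimilation; see Azouani, Olson, and Titi \cite{AOT}.

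\section{Weak solutions of \eqref{dk}}

Sections~\ref{sec_setting} and \ref{sec_weak} fix the setting and solve the auxiliary equations. We prove uniqueness above the critical density in Section~\ref{sec_unique}, existence in Section~\ref{sec_exist}, nonuniqueness in Section~\ref{sec_nonunique}, and irregularity in Section~\ref{sec_fisher}.

\subsection{The setting and the noise}\label{sec_setting}

\begin{assumption}\label{assume}
Let $d\in\N$, $T\in(0,\infty)$, and $\T^d=\R^d/\mathbb{Z}^d$. Let $(B_k)_{k\in\N}$ be independent $d$-dimensional Brownian motions with respect to a complete, right-continuous filtration $(\F_t)_{t\geq0}$ on $(\Omega,\F,\P)$. Let $\xi=\sum_kf_kB_k$, where $\sum_k\norm{f_k}^2_{C^3(\T^d)}<\infty$. Assume that $\langle\xi\rangle_1=\sum_kf_k^2$ is constant and that $\langle\nabla\cdot\xi\rangle_1=\sum_k|\nabla f_k|^2$ is positive on $\T^d$.
\end{assumption}

This covers white noise truncated at any nonzero frequency. The assumption is in force for the rest of the paper. After replacing $\rho$ by $\rho/\rho_*$ and $\xi$ by $\xi/\sqrt{\rho_*}$, we may and do assume that
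\[\textstyle\sum_kf_k^2=2,\qquad\rho_*=1.\]
In particular, $\sum_kf_k\nabla f_k=0$. The initial datum $\rho_0\in L^2(\T^d)$ is always nonnegative, with mass $m=\int\rho_0>0$.

Integrals with no stated domain are over $\T^d$. We write $\norm{\cdot}$ for the norm of $L^2(\T^d)$, and we equip $H^{-1}=H^{-1}(\T^d)$ with the inner product $\langle v,w\rangle_{-1}=\langle v,(1-\Delta)^{-1}w\rangle$. The space $\cH$ consists of the progressively measurable elements of $L^2(\Omega\times[0,T]\times\T^d)$. Inequalities between elements of $H^{-1}$ are meant in the sense of distributions. Stopping times take values in $[0,T]$, and the infimum of an empty set of times is $T$.

We use three standard results. The first is the variational theory \cite[Theorems~4.2.4 and 4.2.5]{LR}. Let $V\subset H\subset V^*$ be a Gelfand triple, and let $A,G$ be progressively measurable coefficients, with $A\colon V\to V^*$ hemicontinuous and of linear growth. Suppose that, for a constant $c$ and an integrable adapted process $F$,
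\begin{align*}
2\langle A(v)-A(w),v-w\rangle+\norm{G(v)-G(w)}_{\rm HS}^2&\leq c\norm{v-w}_H^2,\\
2\langle A(w),w\rangle+\norm{G(w)}_{\rm HS}^2&\leq-c^{-1}\norm{w}_V^2+c\norm{w}_H^2+F.
\end{align*}
Then $\mathrm{d}w=A(w)\dd t+G(w)\dd B$ has, for initial data in $L^2(\Omega;H)$, a unique solution in $L^2(\Omega;C([0,T];H)\cap L^2([0,T];V))$, and It\^o's formula holds for $\norm{w}_H^2$. The second result is that, for $V=H^1$ and $H=L^2$, It\^o's formula also holds for $\int\Psi(w)$ if $\Psi\in C^2$ has a bounded second derivative or if $\Psi(w)=(w\wedge0)^2$; see Krylov \cite{Kry}.

The third is Kunita's theorem \cite[Theorem~4.6.5]{Kun}. The equation $\mathrm{d}X_t=\sum_kf_k(X_t)\dd B_k$, $X_0(y)=y$, generates a flow of $C^1$-diffeomorphisms of $\T^d$, and $X_t(y)$ and $J_t(y)=\det DX_t(y)>0$ are a.s.\ continuous in $(t,y)$. We write $\tilde w_t=w_t\circ X_t$, and for $L>1$ we set
\[\tau_L=\inf\{t\colon\textstyle\max_y(J_t(y)\vee J_t(y)^{-1})\geq L\},\qquad\textrm{so that}\quad\displaystyle\lim_{L\to\infty}\P(\tau_L<T)=0.\]
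Let $\tau_0$ be a stopping time, let $K\geq0$, let $\ell_{\tau_0}$ be bounded and $\F_{\tau_0}$-measurable, and let $h$ be bounded and progressively measurable. Define $\ell$ for $t\geq\tau_0$ by
\begin{equation}\label{flow}
J_t\tilde\ell_t=e^{-K(t-\tau_0)}J_{\tau_0}\tilde\ell_{\tau_0}+\int_{\tau_0}^te^{-K(t-s)}J_s\tilde h_s\dd s.
\end{equation}
For smooth $\psi$ we have $\int\ell_t\psi=\int J_t\tilde\ell_t\,\psi(X_t)$, and $J\tilde\ell$ is of finite variation in time. Since $X$ has generator $\Delta$, It\^o's formula shows that
\begin{equation}\label{flow_eq}
\mathrm{d}\ell=(\Delta\ell-K\ell+h)\dd t-\nabla\cdot(\ell\dd\xi).
\end{equation}

\subsection{Weak solutions and the relaxed equation}\label{sec_weak}

\begin{lem}\label{lem_linear}
Let $w_0\in L^2(\Omega;H^{-1})$ be $\F_0$-measurable and let $h,\sigma\in\cH$. The equation
\[\mathrm{d}w=(\Delta w+h)\dd t-\nabla\cdot(\sigma\dd\xi)\]
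has a unique solution in $\cH\cap L^2(\Omega;C([0,T];H^{-1}))$, which depends continuously on $(w_0,h,\sigma)$. There is $c_\xi>0$ such that, for every stopping time $\tau$,
\begin{equation}\label{energy}
\E\norm{w_\tau}_{-1}^2+\E\int_0^\tau\big(2\norm{w}^2-2\norm{\sigma}^2+c_\xi\norm{\sigma}_{-1}^2\big)\leq\E\norm{w_0}_{-1}^2+2\E\int_0^\tau\big(\norm{w}_{-1}^2+\langle w,h\rangle_{-1}\big).
\end{equation}
\end{lem}

\begin{proof}
Apply the variational theory with $V=L^2$ and $H=H^{-1}$. We have $\langle\Delta w,w\rangle_{-1}=\norm{w}_{-1}^2-\norm{w}^2$, and by Plancherel's theorem the It\^o correction is
\[\textstyle\sum_{k}\sum_{j=1}^d\norm{\partial_j(f_k\sigma)}_{-1}^2=2\norm{\sigma}^2-\sum_k\norm{f_k\sigma}_{-1}^2.\]
Since $2\sigma=\sum_kf_k(f_k\sigma)$ and $\sum_k\norm{f_k}_{C^1}^2<\infty$, the last sum is at least $c_\xi\norm{\sigma}_{-1}^2$.
\end{proof}

We write $\rho[\sigma]$ for the solution with $w_0=\rho_0$ and $h=0$. The map $\sigma\mapsto\rho[\sigma]$ is affine and continuous on $\cH$, and $\int\rho[\sigma]_t=m$ for every $t$.

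\begin{definition}\label{def_sol}
A \emph{weak solution} of \eqref{dk} is a nonnegative, progressively measurable $\rho\in L^1(\Omega\times[0,T]\times\T^d)$ such that, for every $\psi\in C^\infty(\T^d)$, a.s.\ for almost every $t$,
\[\int\rho_t\psi=\int\rho_0\psi+\int_0^t\int\rho\Delta\psi+\sum_k\int_0^t\Big(\int\sqrt\rho f_k\nabla\psi\Big)\cdot\mathrm{d}B_k.\]
\end{definition}

For a weak solution we have $\sqrt\rho\in\cH$, and testing with Fourier modes shows that $\rho=\rho[\sqrt\rho]$. So every weak solution belongs to $\cH$, preserves mass, and has a version that is continuous in $H^{-1}$. We always use this version.

All of our comparison arguments rest on the following lemma, which is proved in Appendix~\ref{sec_app}.

\begin{lem}\label{lem_pos}
Let $\tau_0\leq\tau_1$ be stopping times and let $K\geq0$. Suppose that $r,\sigma,h$ belong to $\cH$ after multiplication by $\one_{[\tau_0,\tau_1]}$, that $r$ is continuous in $H^{-1}$ on $[\tau_0,\tau_1]$ with $\E\norm{r_{\tau_0}}_{-1}^2<\infty$, and that on this interval
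\[\mathrm{d}r=(\Delta r-Kr+h)\dd t-\nabla\cdot(\sigma\dd\xi),\qquad|\sigma|\leq|r|,\qquad h\geq0.\]
If $r_{\tau_0}\geq0$, then a.s.\ $r_t\geq0$ for every $t\in[\tau_0,\tau_1]$.
\end{lem}

We now define the noise coefficient of the controlled equation. For $u,g\in\R$, let
\[\beta(u)=u_+\wedge\sqrt{u_+}\qquad\textrm{and}\qquad b(u,g)=\beta(u)\wedge\sqrt{(u-g)\vee\tfrac12}.\]
For $g\in[0,1/8]$, let
\[\ul(g)=\tfrac12-\sqrt{\tfrac14-g}\qquad\textrm{and}\qquad\uh(g)=\tfrac12+\sqrt{\tfrac14-g}\]
be the roots of $u-g=u^2$. These functions are $2$-Lipschitz. They satisfy $\ul'\geq1$, $g\leq\ul(g)<1/6$, and $5/6<\uh(g)\leq1$.

\begin{lem}\label{lem_b}
The function $b$ is $1$-Lipschitz in $u$, and $0\leq b(u,g)\leq\beta(u)=b(u,0)$. If $g\in[0,1/8]$, then $b(u,g)=u$ for $0\leq u\leq\uh(g)$ and $b(u,g)=\sqrt{u-g}$ for $u\geq\uh(g)$. Consequently,
\begin{equation}\label{defect}
u-g-b(u,g)^2=\big((u-\ul(g))(\uh(g)-u)\big)_+\qquad\textrm{if $g\in[0,1/8]$ and $u\geq\ul(g)$.}
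\end{equation}
Finally, if $[\,\cdot\,]$ denotes the difference between the values at two points of $\R^2$, then
\begin{equation}\label{mono}
[b]^2+\tfrac14[(u-1)_+]^2\leq[u]^2+2[g]^2.
\end{equation}
\end{lem}

\begin{proof}
The first claims follow from the definition. The formulas for $b$ hold because $u^2\leq u-g$ exactly on $[\ul(g),\uh(g)]$, and because $u-g\geq\uh(g)^2>1/2$ for $u\geq\uh(g)$.

For \eqref{mono}, write $[u]=a+z$, where $a=[u\wedge1]$ and $z=[(u-1)_+]$ have the same sign. Then $[\beta]^2\leq(a+z/2)^2\leq[u]^2-\frac34z^2$. The squared increment of the second function in the definition of $b$ is at most $\frac12([u]-[g])^2\leq\frac34[u]^2+\frac32[g]^2$. The increment of a minimum is bounded in modulus by the larger of the two increments, and $z^2\leq[u]^2$.
\end{proof}

\begin{prop}\label{prop_system}
Let $g_0\geq0$ and $K\geq0$ be constants, let $\tau$ be a stopping time, and let $\kappa_t=K\one_{\{t<\tau\}}$. For every $S\in\cH$ the system
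\begin{equation}\label{system}
\begin{aligned}
\mathrm{d}u&=\big(\Delta u+S-\kappa(u\wedge1)\big)\dd t-\nabla\cdot(b(u,g)\dd\xi),&\qquad u(\cdot,0)&=\rho_0+g_0,\\
\partial_tg&=\Delta g+S-\kappa(u\wedge1),&g(\cdot,0)&=g_0,
\end{aligned}
\end{equation}
has a unique variational solution for $V=L^2\times H^1$ and $H=H^{-1}\times L^2$. It satisfies $u-g=\rho[b(u,g)]$ and $\norm{u}_\cH\leq c(1+\norm{S}_\cH)$. The difference of the solutions for two sources satisfies
\begin{equation}\label{stable}
\E\int_0^T\big(\norm{[u]}_{-1}^2+\norm{[g]}^2+\norm{[b(u,g)]}_{-1}^2\big)\leq c\,\E\int_0^T\norm{[S]}_{-1}^2.
\end{equation}
The constant $c$ depends on $K$, but not on the sources.
\end{prop}

\begin{proof}
Let $z=[(u-1)_+]$, so that $[u\wedge1]=[u]-z$. By the computation in Lemma~\ref{lem_linear} and by \eqref{mono}, the drift in It\^o's formula for $\norm{[u]}_{-1}^2+\norm{[g]}^2$ is at most
\begin{align*}
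&-\tfrac12\norm{z}^2-c_\xi\norm{[b]}_{-1}^2-2\norm{\nabla[g]}^2+2\norm{[u]}_{-1}^2+4\norm{[g]}^2\\
&+2\big(\norm{[S]}_{-1}+K\norm{[u]}_{-1}\big)\big(\norm{[u]}_{-1}+\norm{[g]}_{H^1}\big)+2K\norm{z}\big(\norm{[u]}_{-1}+\norm{[g]}\big).
\end{align*}
By Young's inequality this is at most $c(\norm{[u]}_{-1}^2+\norm{[g]}^2+\norm{[S]}_{-1}^2)-c_\xi\norm{[b]}_{-1}^2$. This is the monotonicity condition, and Gr\"onwall's inequality gives \eqref{stable}.

Since $b^2\leq|u|\leq\frac12(1+u^2)$, the drift of $\norm{u}_{-1}^2+\norm{g}^2$ is at most
\[-\tfrac12\norm{u}^2-\norm{\nabla g}^2+c\big(1+\norm{u}_{-1}^2+\norm{g}^2+\norm{S}^2\big).\]
This is the coercivity condition, and it gives the bound on $\norm{u}_\cH$. Hemicontinuity and linear growth are clear. Subtracting the two equations gives $u-g=\rho[b(u,g)]$.
\end{proof}

The choice $g_0=K=0$, $S=0$ gives the unique solution $\bar\rho=\rho[\beta(\bar\rho)]$ of the relaxed equation \eqref{relaxed}. It is nonnegative by Lemma~\ref{lem_pos}.

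\begin{lem}\label{lem_relaxed}
If $\essinf\rho_0>0$, then $\bar\rho>0$ almost everywhere. If $\gamma\in(0,1]$ and $\rho$ is a weak solution with $\sqrt\rho-\rho\leq\gamma$, then $\max_{t\in[0,T]}\E\norm{\rho_t-\bar\rho_t}_{-1}^2\leq c\gamma$, with $c$ depending only on $m$ and $T$.
\end{lem}

\begin{proof}
Define $\ell$ by $J\tilde\ell=L^{-1}\wedge\essinf\rho_0$. It solves \eqref{flow_eq} with $K=0$ and $h=0$. On $[0,\tau_L]$ we have $0<\ell\leq1$, so $\beta(\ell)=\ell$, and Lemma~\ref{lem_pos} applied to $\bar\rho-\ell$ gives $\bar\rho\geq\ell$. The first claim follows as $L\to\infty$.

For the second, $\sqrt\rho=\beta(\rho)+(\sqrt\rho-\rho)_+$ implies $|\sqrt\rho-\beta(\bar\rho)|\leq|\rho-\bar\rho|+\gamma$. Hence $\norm{\sqrt\rho-\beta(\bar\rho)}^2\leq\norm{\rho-\bar\rho}^2+4m\gamma+\gamma^2$. We conclude by \eqref{energy} and Gr\"onwall's inequality.
\end{proof}

The next lemma shows that low densities cannot be avoided.

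\begin{lem}\label{lem_low}
Let $\sigma\in\cH$ satisfy $\rho[\sigma]\geq0$. For every $\delta>0$ and $t\in(0,T]$, the set $\{\sigma<\delta\}$ has positive measure in $\Omega\times[0,t]\times\T^d$.
\end{lem}

\begin{proof}
Some $f_k$ is not constant. So there are an index $j$ and points $x,y$ on a line parallel to the $j$th axis such that $a_k=f_k(x)-f_k(y)$ is not the zero sequence. Since $\sum_kf_k^2$ is constant, the function $f=\sum_ka_kf_k$ satisfies $f(x)=-f(y)=\frac12\sum_ka_k^2>0$. Let $\zeta\geq0$ be a smooth bump function supported near the origin. The function $\zeta(\cdot-x)-\zeta(\cdot-y)$ has mean zero on every line parallel to the $j$th axis, so it equals $\partial_j\psi$ for some $\psi\in C^\infty(\T^d)$. If the support of $\zeta$ is small, then $f\partial_j\psi$ is nonnegative and not identically zero.

The martingale part $M$ of $\int\rho[\sigma]\psi$ is bounded by $2m\norm{\psi}_\infty+mT\norm{\Delta\psi}_\infty$. If $\sigma\geq\delta$ almost everywhere on $[0,t]$, then
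\[\langle M\rangle_t\geq\int_0^t\sum_k\Big(\int\sigma f_k\partial_j\psi\Big)^2\geq\frac{t\delta^2}{\sum_ka_k^2}\Big(\int f\partial_j\psi\Big)^2=:t'>0.\]
Since $M$ is a time change of a Brownian motion, that Brownian motion would be bounded on $[0,t']$ by a deterministic constant, which is impossible.
\end{proof}

\subsection{Uniqueness above the critical density}\label{sec_unique}
Define the stopping time
\begin{equation}\label{taustar}
\tau_*=\inf\Big\{t\in[0,T]\colon\int_0^t|\{\bar\rho_s<1\}|\dd s>0\Big\}.
\end{equation}

\begin{thm}\label{thm_unique}
Every weak solution of \eqref{dk} equals $\bar\rho$ on $[0,\tau_*]$. We have $\P(\tau_*<t)>0$ for every $t\in(0,T]$. If $\essinf\rho_0>1$, then $\tau_*>0$ a.s.
\end{thm}

\begin{proof}
Almost everywhere on $[0,\tau_*]$ we have $\bar\rho\geq1$, and therefore
\[|\sqrt\rho-\beta(\bar\rho)|=\frac{|\rho-\bar\rho|}{\sqrt\rho+\sqrt{\bar\rho}}\leq|\rho-\bar\rho|.\]
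The first claim follows from \eqref{energy} with $\tau=t\wedge\tau_*$ and Gr\"onwall's inequality. The second is Lemma~\ref{lem_low} for $\sigma=\beta(\bar\rho)$.

For the third, let $v=\rho[\sqrt{v\vee1}]$. The coefficient is $\frac12$-Lipschitz, so this equation has a unique variational solution for $H=H^{-1}$. For every $w\in H^1$ we have
\begin{equation}\label{grad}
\textstyle\sum_k|\nabla(f_kw)|^2=2|\nabla w|^2+\langle\nabla\cdot\xi\rangle_1w^2.
\end{equation}
The $L^2$-energy estimate for the Galerkin approximations thus shows that $v\in L^2(\Omega\times[0,T];H^1)$. By uniqueness, $v=\bar\rho$ for as long as $v\geq1$.

Let $\Psi_n(\eta)=(\eta-1+1/n)^{-2d}$ for $\eta\geq1$, and extend $\Psi_n$ to $\eta<1$ by its second order Taylor polynomial at $1$. With $c$ independent of $n$,
\[(\Psi_n')^2\leq2\Psi_n\Psi_n''\qquad\textrm{and}\qquad(\eta\vee1)\Psi_n''\leq c\big(1+\Psi_n^{1+1/d}\big).\]
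Let $W=\Psi_n(v)^{1/2}$ and $Y=\norm{W}^2$. By It\^o's formula and \eqref{grad}, the drift of $Y$ is at most
\[-\frac34\int\Psi_n''(v)|\nabla v|^2+c\int(v\vee1)\Psi_n''(v)\leq-\norm{\nabla W}^2+c+c\int W^{2+2/d}\leq c(1+Y)^3.\]
The last step uses the Gagliardo--Nirenberg inequality $\int W^{2+2/d}\leq c\norm{W}_{H^1}\norm{W}^{1+2/d}$.

We have $Y_0\leq c_0=(\essinf\rho_0-1)^{-2d}$. Let $L>c_0$. By optional stopping, $Y$ stays below $L$ on $[0,t]$ with probability at least $1-p$, where $p=L^{-1}(c_0+ct(1+L)^3)$. On this event $|\{v_s<1\}|\leq Ln^{-2d}$ for all $s\leq t$. Letting $n\to\infty$ gives $\P(\tau_*<t)\leq p$. We let $t\to0$ and then $L\to\infty$.
\end{proof}

\subsection{Existence of weak solutions}\label{sec_exist}
In this section and the next, $\essinf\rho_0>0$. Fix $\gamma\in(0,1/8]$, and fix $g_0\in(0,\gamma)$ so small that $\ul(g_0)-g_0<\essinf\rho_0$.

For a bounded, progressively measurable $S$, we call the solution $(u,g)$ of \eqref{system} with $K=0$ the solution \emph{generated by $S$}. In this case $g_t=g_0+\int_0^te^{(t-s)\Delta}S_s\dd s$, so that
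\begin{equation}\label{holder}
|g_t(x)-g_s(y)|\leq c\norm{S}_\infty\big(|x-y|+|t-s|^{1/2}\big).
\end{equation}

\begin{definition}\label{def_sub}
A \emph{strict subsolution} is a pair $(S,\tau)$, with $S$ bounded and progressively measurable and $\tau$ a stopping time, such that the following holds. For some constant $\mu>0$, called a \emph{margin}, the solution $(u,g)$ generated by $S$ satisfies, a.s.\ for every $t\in[0,\tau]$,
\[\mu\leq g_t\leq\gamma-\mu\qquad\textrm{and}\qquad u_t\geq\ul(g_t)+\mu.\]
\end{definition}

A margin is at most $1/16$, and it may always be decreased. By the choice of $g_0$, the pair $(0,0)$ is a strict subsolution. We first show that strict subsolutions can be continued.

\begin{prop}\label{prop_extend}
For every strict subsolution $(S,\tau)$ and $\ve>0$ there is a strict subsolution $(S',\tau')$ such that $S'=S$ on $[0,\tau)$, $\tau'\geq\tau$, and $\P(\tau'<T)\leq\ve$.
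\end{prop}

\begin{proof}
The idea is to lower $g$ quickly to a constant so small that the flow is unlikely to dilute $u$ down to $\ul(g)$. Let $\mu$ be a margin. Choose $L$ with $\P(\tau_L<T)\leq\ve/2$, let $\delta=\mu/(2L^2)$, and choose a constant $g_1>0$ with $\ul(g_1)\leq\delta/(2L^2)$.

For $t_1>0$, let $S'=S$ before $\tau$, let $S'_t=-t_1^{-1}e^{(t-\tau)\Delta}(g_\tau-g_1)$ on $[\tau,\tau+t_1)$, and let $S'=0$ afterwards. The solution $(u',g')$ generated by $S'$ equals $(u,g)$ on $[0,\tau]$. For $t\geq\tau$,
\[g'_t=g_1+(1-\vartheta_t)e^{(t-\tau)\Delta}(g_\tau-g_1)\in[g_1,\gamma-\mu],\qquad\textrm{where}\quad\vartheta_t=\frac{t-\tau}{t_1}\wedge1.\]
All time intervals below are intersected with $[0,T]$.

On $[\tau,\tau+t_1]$ define $\ell$ by \eqref{flow} with $K=0$, $h=S'$, and $\ell_\tau=\ul(g_\tau)+\mu$. The functions $X$, $J$, and $(s,x)\mapsto e^{s\Delta}g_\tau(x)$ are continuous. So a.s.\ as $t_1\to0$, uniformly on $[\tau,\tau+t_1]\times\T^d$,
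\[\tilde\ell=\ul(\tilde g_\tau)+\mu-\vartheta(\tilde g_\tau-g_1)+o(1)\qquad\textrm{and}\qquad\tilde g'=\tilde g_\tau-\vartheta(\tilde g_\tau-g_1)+o(1).\]
Since $\ul'\geq1$, we can fix $t_1$ so small that, with probability at least $1-\ve/2$,
\begin{equation}\label{ext1}
\ul(g')+\mu/2\leq\ell\leq1/2\qquad\textrm{on}\;\;[\tau,\tau+t_1].
\end{equation}
On $[\tau+t_1,T]$ define $\ell'$ by $J_t\tilde\ell'_t=\delta J_{\tau+t_1}$. On the event $\{\tau_L=T\}$,
\begin{equation}\label{ext2}
\delta L^{-2}\leq\ell'\leq1/2\qquad\textrm{on}\;\;[\tau+t_1,T].
\end{equation}
Let $\tau'$ be the infimum of the times $t\geq\tau$ at which \eqref{ext1} or \eqref{ext2} fails. Then $\P(\tau'<T)\leq\ve$.

Up to $\tau'$ we have $b(\ell,g')=\ell$ and $b(\ell',g')=\ell'$ on the respective intervals. Since $b$ is $1$-Lipschitz in $u$, Lemma~\ref{lem_pos} gives $u'\geq\ell$ on $[\tau,(\tau+t_1)\wedge\tau']$. In particular $u'\geq\mu/2\geq\delta$ at the end of this interval. A second application gives $u'\geq\ell'\geq\ul(g_1)+\delta/(2L^2)$ on $[\tau+t_1,\tau']$. Hence $(S',\tau')$ is a strict subsolution with margin $g_1$.
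\end{proof}

The next proposition is the main step. It makes the defect \eqref{defect} small while barely changing the noise coefficient in $H^{-1}$.

\begin{prop}\label{prop_perturb}
Let $(S,\tau)$ be a strict subsolution that generates $(u,g)$, and let $\ve>0$. There is a strict subsolution $(S',\tau')$ that generates $(u',g')$ such that $\tau'\leq\tau$, $\P(\tau'<T)\leq\P(\tau<T)+\ve$, and
\[\E\int_0^T\norm{b(u',g')-b(u,g)}_{-1}^2\leq\ve,\qquad\E\int_0^{\tau'}\int\big(u'-g'-b(u',g')^2\big)\leq\ve.\]
\end{prop}

\begin{proof}
Take a margin $\mu\leq\ve/(4T)$. Choose $L$ with $\P(\tau_L<T)\leq\ve/4$ and replace $\tau$ by $\tau\wedge\tau_L$. We will choose a damping rate $K$ first and a frequency $n$ second.

\textbf{The pattern}. On $[0,\tau]$ define
\[Q^-=\ul(g)+\frac\mu2,\qquad Q^+=\uh(g)-\frac\mu2,\qquad\bar Q=u\wedge Q^+,\qquad\theta=\frac{\bar Q-Q^-}{Q^+-Q^-}\in[0,1].\]
The functions $Q^\pm$ are continuous, while $\theta$ is only measurable. For $y\in\T^d$ and $z\in[0,1)$ let
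\[\cQ_t(y,z)=\tilde Q_t^-(y)+\big(\tilde Q_t^+(y)-\tilde Q_t^-(y)\big)\one_{\{z<\tilde\theta_t(y)\}}.\]
Define the progressively measurable field $Q^n$ by $\tilde Q^n_t(y)=\cQ_t(y,\{ny_1\})$, where $\{\cdot\}$ is the fractional part. Let $R^n=Q^n-\bar Q$ on $[0,\tau)$, and let $R^n=0$ afterwards.

For $\varphi\in L^1(\T^d)$ and measurable $\vartheta\colon\T^d\to[0,1]$,
\begin{equation}\label{equi}
\lim_{n\to\infty}\int\varphi(y)\one_{\{\{ny_1\}<\vartheta(y)\}}\dd y=\int\varphi\vartheta.
\end{equation}
Indeed, for simple $\vartheta$ this is the weak convergence of periodic oscillations. The general case follows by taking $\varphi\geq0$ and approximating $\vartheta$ uniformly from above and below. After the change of variables $x=X_t(y)$, \eqref{equi} shows that $R^n_t\to0$ weakly in $L^2(\T^d)$ for almost every $(\omega,t)$. Since $|R^n|\leq1$ and $L^2$ embeds compactly in $H^{-1}$,
\begin{equation}\label{Rn}
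\lim_{n\to\infty}\E\int_0^T\norm{R^n}_{-1}^2=0.
\end{equation}

\textbf{The barrier}. For $K>0$ define $\ell^n$ on $[0,\tau]$ by \eqref{flow} with $\tau_0=0$, $\ell_0^n=Q_0^-$, and $h=S+KQ^n$. That is,
\begin{equation}\label{barrier}
J_t\tilde\ell^n_t=e^{-Kt}Q^-_0+\int_0^te^{-K(t-s)}J_s\big(\tilde S_s+K\tilde Q^n_s\big)\dd s.
\end{equation}
Write $\mathcal{E}_K\varphi(t)=e^{-Kt}\varphi_0+\int_0^tKe^{-K(t-s)}\varphi_s\dd s$, and let
\[D_t=\frac{L^2\norm{S}_\infty}{K}+L\sum_\pm\max_y\big|\mathcal{E}_K(J\tilde Q^\pm)(t)-J_t\tilde Q^\pm_t\big|.\]
The process $D$ is continuous, adapted, and independent of $n$. Since $Q^-\leq Q^n\leq Q^+$ and $L^{-1}\leq J\leq L$,
\begin{equation}\label{barrier_bounds}
Q^--D\leq\ell^n\leq Q^++D\qquad\textrm{on}\;\;[0,\tau].
\end{equation}
The functions $J\tilde Q^\pm$ are uniformly continuous, so $\max_{t\leq\tau}D_t\to0$ a.s.\ as $K\to\infty$.

Formula \eqref{barrier} also gives
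\[\int|\ell^n_t-Q^n_t|\leq(1+L)e^{-Kt}+\frac{L\norm{S}_\infty}{K}+\int_0^tKe^{-K(t-s)}\int|J_t\tilde Q^n_t-J_s\tilde Q^n_s|\dd y\dd s.\]
As a function of $z$, the quantity $|J_t\cQ_t-J_s\cQ_s|$ is a linear combination of $1$ and the indicators of $\{z<\tilde\theta_t\}$, $\{z<\tilde\theta_s\}$, and $\{z<\tilde\theta_t\wedge\tilde\theta_s\}$. The coefficients are bounded functions of $y$. By \eqref{equi}, the inner integral converges as $n\to\infty$ to $\norm{J_t\cQ_t-J_s\cQ_s}_{L^1(\T^d\times[0,1))}$. Regard $G=\one_{[0,\tau]}J\cQ$ as an element of $L^1(\R\times\Omega\times\T^d\times[0,1))$, with time as the first variable. By dominated convergence,
\[\limsup_{n\to\infty}\E\int_0^\tau\int|\ell^n-Q^n|\leq\frac{1+L+TL\norm{S}_\infty}{K}+\int_0^\infty Ke^{-Ks}\norm{G-G(\cdot-s)}_{L^1}\dd s.\]
The righthand side tends to zero as $K\to\infty$, by the continuity of translations in $L^1$. We now fix $K$ so large that $K\mu\geq2\norm{S}_\infty$, $D_0<\mu/8$, and
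\begin{equation}\label{choiceK}
\P\big(\max_{t\leq\tau}D_t\geq\mu/8\big)\leq\frac\ve4,\qquad\limsup_{n\to\infty}\E\int_0^\tau\int|\ell^n-Q^n|\leq\frac\ve8.
\end{equation}

\textbf{The new solution}. Let $\kappa=K\one_{\{t<\tau\}}$. The pair $(u,g)$ solves \eqref{system} with this $\kappa$ and with the source $S+\kappa(u\wedge1)$. Let $(u^n,g^n)$ solve the same system with the source $S+\kappa(u\wedge1)+\kappa R^n$. By Proposition~\ref{prop_system} and \eqref{Rn}, the $u^n$ are bounded in $\cH$, and
\begin{equation}\label{conv}
\lim_{n\to\infty}\E\int_0^T\big(\norm{u^n-u}_{-1}^2+\norm{g^n-g}^2+\norm{b(u^n,g^n)-b(u,g)}_{-1}^2\big)=0.
\end{equation}
On $[0,\tau]$, the equation for $u^n$ can be written as
\begin{equation}\label{un}
\mathrm{d}u^n=\big(\Delta u^n-Ku^n+S+KQ^n+h^n\big)\dd t-\nabla\cdot(b(u^n,g^n)\dd\xi),
\end{equation}
where $h^n=K(u\wedge1-\bar Q)+K(u^n-1)_+\geq0$. We have $S+KQ^n\geq0$ and $|b(u^n,g^n)|\leq|u^n|$, so Lemma~\ref{lem_pos} gives $u^n\geq0$ on $[0,\tau]$. It follows that
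\[S^n=S+\kappa\big(R^n+u\wedge1-u^n\wedge1\big)\]
satisfies $|S^n|\leq\norm{S}_\infty+2K$, and $(u^n,g^n)$ is the solution generated by $S^n$. By \eqref{holder}, the $g^n$ have a common deterministic modulus of continuity. Together with \eqref{conv}, this shows that $g^n\to g$ uniformly on $[0,T]\times\T^d$, in probability.

\textbf{The constraints}. Let
\[\tau^n=\tau\wedge\inf\big\{t\leq\tau\colon D_t\geq\mu/8\;\;\textrm{or}\;\;\norm{g^n_t-g_t}_\infty\geq\mu/16\big\}.\]
By \eqref{choiceK}, $\P(\tau^n<\tau)\leq\ve/2$ for large $n$. On $[0,\tau^n]$ we have $\mu/4\leq g^n\leq\gamma-\mu/4$. There $\ul(g^n)$ and $\uh(g^n)$ differ from $\ul(g)$ and $\uh(g)$ by at most $\mu/8$, so \eqref{barrier_bounds} gives
\[\ul(g^n)+\mu/4\leq\ell^n\leq\uh(g^n).\]
In particular $b(\ell^n,g^n)=\ell^n$. By \eqref{flow_eq} and \eqref{un}, the difference $r=u^n-\ell^n$ satisfies the hypotheses of Lemma~\ref{lem_pos} on $[0,\tau^n]$, with $h=h^n$ and $\sigma=b(u^n,g^n)-b(\ell^n,g^n)$. Therefore
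\begin{equation}\label{above}
u^n\geq\ell^n\qquad\textrm{on}\;\;[0,\tau^n],
\end{equation}
and $(S^n,\tau^n)$ is a strict subsolution with margin $\mu/4$.

\textbf{The defect}. We work on $[0,\tau^n)$. By \eqref{defect}, the function $\mathcal{D}^n=u^n-g^n-b(u^n,g^n)^2$ is bounded by each of $u^n-\ul(g^n)$ and $(\uh(g^n)-u^n)_+$. Where $Q^n=Q^+$, the second bound and \eqref{above} give
\[\mathcal{D}^n\leq\mu+|Q^n-\ell^n|.\]
Where $Q^n=Q^-$, the first bound gives
\[\mathcal{D}^n\leq\mu+|Q^n-\ell^n|+(u^n-\ell^n).\]
Let $\chi=\one_{\{u<Q^+\}}$, which does not depend on $n$. The second case occurs only where $\chi=1$. Wherever $\chi=1$ we have $\bar Q=u$, and so $0\leq u^n-\ell^n=(u^n-u-R^n)+(Q^n-\ell^n)$. Hence, in both cases,
\[\mathcal{D}^n\leq\mu+2|Q^n-\ell^n|+\chi(u^n-u-R^n).\]
The sequence $u^n-u-R^n$ is bounded in $\cH$, and it tends to zero in $L^2(\Omega\times[0,T];H^{-1})$. Approximating $\chi$ by its spatial mollifications, we obtain
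\[\lim_{n\to\infty}\E\int_0^\tau\Big|\int\chi(u^n-u-R^n)\dd x\Big|\dd t=0.\]
With \eqref{choiceK} this gives $\limsup_n\E\int_0^{\tau^n}\int\mathcal{D}^n\leq\mu T+\ve/4\leq\ve/2$. In view of \eqref{conv}, the pair $(S^n,\tau^n)$ has all of the required properties when $n$ is large.
\end{proof}

We now set up the Baire argument. Let
\[\cC=\big\{\sigma\in\cH\colon\sigma\geq0,\;\;\sigma^2\leq\rho[\sigma],\;\;\sigma\leq\rho[\sigma]+\gamma\big\},\qquad\mathsf{d}(\sigma,\sigma')^2=\E\int_0^T\norm{\sigma-\sigma'}_{-1}^2.\]
By the preservation of mass, every $\sigma\in\cC$ satisfies $\norm{\sigma_t}^2\leq m$ almost everywhere, and
\begin{equation}\label{maxnorm}
mT-\norm{\sigma}_\cH^2=\E\int_0^T\int\big(\rho[\sigma]-\sigma^2\big)\geq0.
\end{equation}
Equality holds if and only if $\sigma=\sqrt{\rho[\sigma]}$, in which case $\rho[\sigma]$ is a weak solution.

The set $\cC$ is bounded, convex, and closed in $\cH$, so it is weakly compact. It follows that $(\cC,\mathsf{d})$ is complete, and that convergence in $(\cC,\mathsf{d})$ implies weak convergence in $\cH$. In particular, $\norm{\cdot}_\cH$ is lower semicontinuous on $(\cC,\mathsf{d})$.

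Let $\cX_0$ be the set of $\sigma\in\cH$ with the following property: for every $\ve>0$ there is a strict subsolution $(S,\tau)$, generating $(u,g)$, such that $\P(\tau<T)\leq\ve$ and $\sigma=b(u,g)$ on $[0,\tau)$. On this interval $\rho[\sigma]=u-g$, so \eqref{defect} and the bound $b(u,g)\leq u$ show that $\cX_0\subseteq\cC$. Let $\cX$ be the closure of $\cX_0$ in $(\cC,\mathsf{d})$.

\begin{thm}\label{thm_exist}
The complete metric space $\cX$ is nonempty, and $\cX_{\rm sol}=\{\sigma\in\cX\colon\sigma=\sqrt{\rho[\sigma]}\}$ is a dense $G_\delta$ subset of it. For every $\sigma\in\cX_{\rm sol}$, the process $\rho=\rho[\sigma]$ is a weak solution of \eqref{dk} that almost everywhere avoids the interval $(\ul(\gamma)^2,\uh(\gamma)^2)$.
\end{thm}

\begin{proof}
Starting from any strict subsolution $(S,\tau)$, apply Proposition~\ref{prop_extend} repeatedly. This gives strict subsolutions $(S^j,\tau^j)$, each extending the previous one, with $\P(\tau^j<T)\leq2^{-j}$. The processes $b(u^j,g^j)$ are consistent on the intervals $[0,\tau^j)$, where they satisfy $\norm{b(u^j,g^j)}^2\leq m$. They therefore define an element of $\cX_0$ that equals $b(u,g)$ on $[0,\tau)$. Applying this to $(0,0)$ shows that $\cX_0$ is nonempty.

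By \eqref{maxnorm}, $\cX_{\rm sol}$ is the intersection of the open sets
\[\mathcal{O}_j=\{\sigma\in\cX\colon\norm{\sigma}_\cH^2>mT-1/j\}.\]
To see that they are dense, let $\sigma\in\cX_0$ and $\ve>0$, and take $(S,\tau)$ as in the definition of $\cX_0$. Let $(S',\tau')$ be given by Proposition~\ref{prop_perturb}, and extend it as above to some $\sigma'\in\cX_0$. The event $\{\tau'=T\}$ has probability at least $1-2\ve$, and on it $\sigma=b(u,g)$ and $\sigma'=b(u',g')$. On its complement we use $\norm{\sigma_t}^2,\norm{\sigma'_t}^2\leq m$. This yields
\[\mathsf{d}(\sigma,\sigma')^2\leq(1+8mT)\ve\qquad\textrm{and}\qquad mT-\norm{\sigma'}_\cH^2\leq(1+2mT)\ve.\]
So every $\mathcal{O}_j$ is dense, and Baire's theorem applies. The last claim is the inequality $\sqrt\rho-\rho\leq\gamma$ in the definition of $\cC$.
\end{proof}

The construction applies in particular when $(\F_t)$ is the completed filtration of the Brownian motions. The solutions are then probabilistically strong.

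\subsection{Nonuniqueness of weak solutions}\label{sec_nonunique}

\begin{thm}\label{thm_nonunique}
Let $\essinf\rho_0>0$. For every $\gamma\in(0,1/8]$, the solutions of Theorem~\ref{thm_exist} have uncountably many distinct laws. If $\tau$ is a stopping time such that all weak solutions agree on $[0,\tau]$, then $\tau\leq\tau_*$ a.s.
\end{thm}

\begin{proof}
We consider laws on $L^2([0,T];H^{-2})$. The It\^o isometry gives
\[\max_{t\in[0,T]}\E\norm{\rho[\sigma]_t-\rho[\sigma']_t}_{H^{-2}}^2\leq c\,\mathsf{d}(\sigma,\sigma')^2.\]
So, for every law $\nu$, the set $\cX_\nu$ of those $\sigma\in\cX$ for which $\rho[\sigma]$ has law $\nu$ is closed. Suppose that countably many of these sets cover $\cX_{\rm sol}$. Since $\cX_{\rm sol}$ is a dense $G_\delta$ set, one of them has nonempty interior in $\cX$. This interior contains some $\sigma\in\cX_0$ and a sequence $\sigma_n\in\cX_{\rm sol}$ that converges to $\sigma$.

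Then $\rho[\sigma_n]\to\rho[\sigma]$ weakly in $\cH$. These processes have the same law, and hence the same norm in $\cH$, so the convergence is strong. Therefore $\sigma_n=\sqrt{\rho[\sigma_n]}$ converges to $\sqrt{\rho[\sigma]}$, and $\sigma=\sqrt{\rho[\sigma]}$. But a strict subsolution satisfies $u>\ul(g)$. By \eqref{defect} its defect vanishes only where $u\geq\uh(g)$, and there $b(u,g)\geq\uh(g)$. Hence $\sigma\geq5/6$ almost everywhere, which contradicts Lemma~\ref{lem_low}.

For the second claim, let $\rho^\gamma$ be a solution from Theorem~\ref{thm_exist} with parameter $\gamma$. By Lemma~\ref{lem_relaxed}, $\rho^\gamma\to\bar\rho$ as $\gamma\to0$. If these solutions all agree on $[0,\tau]$, they equal $\bar\rho$ there. Then $\sqrt{\bar\rho}-\bar\rho\leq\gamma$ on $[0,\tau]$ for every $\gamma$. Since $\bar\rho>0$, it follows that $\bar\rho\geq1$ almost everywhere on $[0,\tau]$, and so $\tau\leq\tau_*$.
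\end{proof}

The interval $(\ul(\gamma)^2,\uh(\gamma)^2)$ increases to $(0,1)$ as $\gamma\to0$. Conversely, a solution that avoids $(\ve,1-\ve)$ satisfies $\sqrt\rho-\rho\leq\sqrt\ve$. Parts (i)--(iii) of Theorem~\ref{thm_main} therefore follow from Lemma~\ref{lem_relaxed} and Theorems~\ref{thm_unique}, \ref{thm_exist}, and \ref{thm_nonunique}.

\subsection{The Fisher information}\label{sec_fisher}
The following theorem holds on any filtered probability space that satisfies Assumption~\ref{assume}, so it also applies to martingale solutions. Since $T$ is arbitrary, it proves part (iv) of Theorem~\ref{thm_main}.

\begin{thm}\label{thm_fisher}
Let $\rho_0\in L^2(\T^d)$ be nonnegative and nonzero. No weak solution of \eqref{dk} satisfies $\sqrt\rho\in L^2([0,T];H^1(\T^d))$ almost surely.
\end{thm}

\begin{proof}
Suppose that $v=\sqrt\rho$ has this regularity. We show first that $\rho$ has no vacuum, and then that it must have vacuum. Call a time $t$ \emph{good} if $\rho_t\in L^2(\T^d)$ a.s. Almost every time is good.

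\textbf{The chain rule}. Let $t_0<t_1$ be good. Let $\Psi(t,\eta)\geq0$ be of class $C^{1,2}$ on $[t_0,t_1]\times[0,\infty)$, convex in $\eta$, and zero for $\eta\geq1/8$. With primes denoting derivatives in $\eta$, we claim that
\begin{equation}\label{chain}
\E\int\Psi(t,\rho_t)\Big|_{t=t_0}^{t=t_1}=\E\int_{t_0}^{t_1}\int\Big(\partial_t\Psi+\tfrac12\langle\nabla\cdot\xi\rangle_1\rho\Psi''+(1-4\rho)\Psi''|\nabla v|^2\Big),
\end{equation}
where the derivatives of $\Psi$ are evaluated at $(t,\rho)$.

Let a subscript $\ve$ denote convolution in space with a nonnegative mollifier. By It\^o's formula, the drift of $\int\Psi(t,\rho_\ve)$ is
\[\int\Big(\partial_t\Psi(t,\rho_\ve)-\Psi''(t,\rho_\ve)|\nabla\rho_\ve|^2+\tfrac12\Psi''(t,\rho_\ve)\textstyle\sum_k|\nabla(f_kv)_\ve|^2\Big).\]
We stop at $\theta_n=\inf\{t\colon\int_0^t\norm{\nabla v}^2\geq n\}$ and take expectations. Stopping changes the boundary terms by at most $2\norm{\Psi}_\infty\P(\theta_n<T)$. Since $\nabla\rho=2v\nabla v$, the Cauchy--Schwarz inequality gives $|\nabla\rho_\ve|^2\leq4\rho_\ve(|\nabla v|^2)_\ve$. As $\Psi''$ vanishes for $\eta\geq1/8$, the second term is uniformly integrable, and it converges to $-4\rho\Psi''|\nabla v|^2$. The limit of the third term is given by \eqref{grad}. Letting $\ve\to0$ and then $n\to\infty$, with monotone convergence in the gradient term, proves \eqref{chain}.

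\textbf{The absence of vacuum}. Take $\Psi=(\delta-\eta)_+^3$ for $\delta\leq1/8$. Letting $t_0\to0$ and $t_1\to T$ in \eqref{chain}, we obtain
\[3\,\E\int_0^T\int(\delta-\rho)_+|\nabla v|^2\leq\delta^3.\]
The function $w_\delta=(1-\rho/\delta)_+^2$ satisfies $|\nabla w_\delta|^2\leq16\delta^{-2}(\delta-\rho)_+|\nabla v|^2$. Hence $\E\int_0^T\norm{\nabla w_\delta}^2\leq6\delta$. As $\delta\to0$ we have $w_\delta\to\one_{\{\rho=0\}}$ in $\cH$, so this indicator is constant in space for almost every $(\omega,t)$. Since the mass is positive, $\rho>0$ almost everywhere.

\textbf{The formation of vacuum}. By Lemma~\ref{lem_low} and the previous step, there are good times $t_0<t_1$ such that $\E|\{\rho_{t_0}<1/16\}|>0$ and such that a.s.\ $\rho_{t_1}>0$ almost everywhere. Let $\alpha=\frac12\min\langle\nabla\cdot\xi\rangle_1>0$. For $\delta>0$ let
\[\lambda(t)=\frac{1}{\alpha(t_1-t)+\delta}\qquad\textrm{and}\qquad\Psi(t,\eta)=\big(e^{-\lambda(t)\eta}-e^{-\lambda(t_0)/8}\big)_+^3.\]
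Since $\dot\lambda=\alpha\lambda^2$, the function $e^{-\lambda(t)\eta}$ is annihilated by $\partial_t+\alpha\eta\partial_\eta^2$; it is the exponential martingale of Feller's branching diffusion. The function $\Psi$ is a convex, nondecreasing function of it. So $\Psi$ is convex in $\eta$, and $\partial_t\Psi+\alpha\eta\Psi''\geq0$. Since $\lambda$ is increasing, $\Psi$ vanishes for $\eta\geq1/8$. By \eqref{chain},
\[\E\int\Psi(t_0,\rho_{t_0})\leq\E\int\Psi(t_1,\rho_{t_1})\leq\E\int e^{-\rho_{t_1}/\delta}.\]
As $\delta\to0$, the lefthand side has a positive limit and the righthand side tends to zero. This contradiction proves the theorem.
\end{proof}

\appendix

\section{The proof of Lemma~\ref{lem_pos}}\label{sec_app}

The equation for $r$ is degenerate and its noise coefficient is only measurable, so the usual maximum principle does not apply directly. After shifting time by $\tau_0$ and multiplying by $e^{Kt}$, we may assume that $\tau_0=0$ and $K=0$. Write $\sigma=\alpha r$, with $\alpha$ progressively measurable and $|\alpha|\leq1$. After time $\tau_1$, set $\alpha=h=0$ and continue $r$ by the heat flow.

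For $\delta\in(0,1)$, the variational theory with $H=H^{-1}$ gives a unique solution $r^\delta\in\cH$ of
\begin{equation}\label{app}
\mathrm{d}r^\delta=(\Delta r^\delta+h)\dd t-(1-\delta)\nabla\cdot(\alpha r^\delta\dd\xi),\qquad r^\delta_0=r_0.
\end{equation}
We claim that $r^\delta\geq0$. By \eqref{energy}, for fixed $\delta$, the solution depends continuously in $\cH$ on $(r_0,h)\in L^2(\Omega;H^{-1})\times\cH$, and on $\alpha$ under convergence in measure with $|\alpha|\leq1$. We may therefore replace $r_0$, $h$, and $\alpha$ by their spatial mollifications. Then $\nabla\alpha$ is bounded, and \eqref{grad} gives the pointwise bound
\[(1-\delta)^2\textstyle\sum_k|\nabla(f_k\alpha w)|^2\leq2(1-\delta)|\nabla w|^2+cw^2.\]
So \eqref{app} is monotone and coercive for $V=H^1$ and $H=L^2$, and its solution belongs to $L^2(\Omega\times[0,T];H^1)$. By It\^o's formula, the same bound, and $h\geq0$, the drift of $\norm{r^\delta\wedge0}^2$ is at most $c\norm{r^\delta\wedge0}^2$. Gr\"onwall's inequality proves the claim.

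It remains to let $\delta\to0$. By the convexity of the square,
\[|(1-\delta)\alpha r^\delta-\alpha r|^2\leq|(1-\delta)(r^\delta-r)+\delta(-r)|^2\leq|r^\delta-r|^2+\delta r^2.\]
Estimate \eqref{energy} and Gr\"onwall's inequality give $\E\norm{r^\delta_t-r_t}_{-1}^2\leq c\delta\norm{r}_\cH^2$ for every $t$. Hence $r\geq0$ almost everywhere, and by continuity in $H^{-1}$ this holds a.s.\ at every time. \qed

\end{document}
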